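\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[a4paper,top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Coarse Betti numbers and algebraicity]
{On coarse Betti numbers and algebraicity of complex analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

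\keywords{Algebraic sets, persistent homology, quasisymmetric mappings, characteristic cycle, tangent cone at infinity}
\subjclass[2020]{32C25; 32S50; 32S60; 30L10}

\begin{abstract}
We prove that a closed complex analytic set $X\subset\C^n$ is algebraic if and only if, for some $\lambda>1$, the maps $H_*(X\cap B(x,r))\to H_*(X\cap B(x,\lambda r))$ have uniformly bounded rank. The singularities, dimension and codimension of $X$ are arbitrary. This follows from a local estimate: these ranks determine the volume of the characteristic cycle of $X$ up to a bounded factor, and hence bound the volume and the curvature integrals of $X$. In particular, algebraicity is a quasisymmetric invariant. Moreover, a pure dimensional analytic set is an affine linear subspace if it is quasisymmetric to a Euclidean space at infinity, or if it is a linearly locally contractible topological manifold.
\end{abstract}

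\maketitle

\section{Introduction}

A basic problem in the metric geometry of complex analytic sets is to decide how much of the analytic structure can be recovered from the underlying metric space. Locally, a germ which is bi-Lipschitz homeomorphic to a ball is smooth (\cite{BFLS}, \cite{S16}). Fernandes and Sampaio \cite{FS20} obtained the global counterpart: a pure dimensional algebraic set which is bi-Lipschitz homeomorphic to a Euclidean space at infinity is affine. To pass from algebraic to analytic sets, one has to recognize algebraicity from the metric. Sampaio \cite{S22} proved that algebraicity is preserved by bi-Lipschitz homeomorphisms at infinity. Sampaio and da Silva \cite{SS} showed that it even suffices for the analytic set to be bi-Lipschitz homeomorphic at infinity to a set definable in an o-minimal structure, which extends the definable Chow theorem of Peterzil and Starchenko \cite{PS}. Both proofs transport a volume bound by the bi-Lipschitz mapping and apply the theorem of Stoll and Bishop (\cite{Stoll}, \cite{Bishop}). Criteria in terms of the tangent cone at infinity are given in \cite{DR}, \cite{S22} and \cite{S26}.

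In this paper we show that algebraicity can be read from the topology of metric balls, with no assumption on the size of the set or of its tangent cones. We count the homology classes of a ball of $X$ which survive in a concentric ball $\lambda$ times larger. If $X$ is algebraic, this number is bounded by the Milnor--Thom inequality \cite{Milnor}. We prove the converse, with a bound for the degree which is linear in that number (Theorem \ref{chow}). It contains the results of \cite{PS}, \cite{S22} and \cite{SS} on definable sets and bi-Lipschitz mappings quoted above. It also applies to quasisymmetric mappings, which carry no volume bound and may even change the Hausdorff dimension. The proof rests on a two-sided local comparison between these numbers and the volume of the characteristic cycle (Theorem \ref{local}).

As a consequence, the rigidity theorems of \cite{FS20} and \cite{S22} for Lipschitz regular sets hold under quasisymmetric regularity, and also for linearly locally contractible manifolds, where no parametrization is given (Theorem \ref{rigidity}). We deduce an a priori curvature estimate (Corollary \ref{curvature}). We also remove the algebraicity and the degree bound from the recent gap theorem \cite{FS26} for sets of small distortion (Corollary \ref{gap}).

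The main tools are the characteristic cycle and the Morse theory of distance functions, treated in Sections \ref{cycle} and \ref{distance}. Both are classical. The index computation is that of Andreotti and Frankel \cite{AF}, the averaging belongs to the integral geometry of \cite{Griffiths}, and the singular theory comes from \cite{GM} and \cite{KS}. Upper bounds for topology in terms of the characteristic cycle are due to Massey \cite{Massey}, and upper bounds for coarse homological counts of analytic sets, of a different kind, appear in \cite{BPPSS}. Our contribution is the lower bound. Its difficulty is that critical points of adjacent indices may cancel. On a complex set, however, the average numbers of critical points of different indices scale with different powers of the radius. We exploit this by examining each index at a scale of its own.

\section{Preliminaries}\label{preliminaries}

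Subsets of Euclidean spaces carry the induced Euclidean metric. We write $B(x,r)$ for the open Euclidean ball, $B_X(x,r)=X\cap B(x,r)$, and $\HH^m$ for the Hausdorff measure. Homology and cohomology have coefficients in an arbitrary field $\kk$, and no constant depends on $\kk$. Analytic subsets are complex analytic and closed. \emph{Definable} means definable in some o-minimal expansion of the real field.

\begin{definition}
Let $X\subset\R^m$ and $\lambda>1$. The {\bf coarse Betti number} of $X$ at $x\in X$ and scale $r>0$ is
$$b_\lambda(X;x,r)=\rank\big(H_*(B_X(x,r))\to H_*(B_X(x,\lambda r))\big),$$
where the rank is summed over all degrees. For an open set $U$, we put
$$\beta_\lambda(X;U)=\sup\{b_\lambda(X;x,r);\ x\in X,\ B(x,\lambda r)\subset U\}$$
(with $\sup\emptyset=0$), and $\beta_\lambda(X)=\beta_\lambda(X;\R^m)$. We say that $X$ has {\bf bounded coarse Betti numbers} if $\beta_\lambda(X)<\infty$ for some $\lambda>1$.
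\end{definition}

\begin{definition}
A set $X\subset\R^m$ is {\bf linearly locally contractible} if there is $\lambda>1$ such that the inclusion $B_X(x,r)\subset B_X(x,\lambda r)$ is null-homotopic for all $x\in X$ and all $r>0$.
\end{definition}

We say that either property holds {\bf at infinity} if there are $\varepsilon_0,R_0>0$ such that the required bound, or null-homotopy, holds whenever $\|x\|\ge R_0$ and $r\le\varepsilon_0\|x\|$.

\begin{definition}[See \cite{Heinonen}]
Let $\eta$ be a homeomorphism of $[0,\infty)$. A homeomorphism $f\colon X\to Y$ is {\bf $\eta$-quasisymmetric} if
$$\frac{\|f(x)-f(y)\|}{\|f(x)-f(z)\|}\le\eta\left(\frac{\|x-y\|}{\|x-z\|}\right)\quad\mbox{for all } x,y,z\in X,\ x\ne z.$$
Two unbounded sets $X$ and $Y$ are {\bf quasisymmetric at infinity} if there are bounded sets $K,K'$ and a quasisymmetric homeomorphism $X\setminus K\to Y\setminus K'$.
\end{definition}

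Bi-Lipschitz mappings are quasisymmetric, and so are the restrictions of quasiconformal homeomorphisms of $\R^m$, $m\geq 2$. A quasisymmetric mapping sends bounded sets to bounded sets, and its inverse is quasisymmetric.

\begin{lemma}\label{qs}
Let $f\colon X\to Y$ be an $\eta$-quasisymmetric homeomorphism of unbounded sets. Let $\lambda,\lambda'>1$ satisfy $\eta(1/\lambda')<1/\lambda$. For $x\in X$ and $r>0$, put
$\rho=\inf\{\|f(z)-f(x)\|;\ z\in X,\ \|z-x\|\ge\lambda' r\}$. Then
$$f(B_X(x,r))\subset B_Y(f(x),\rho/\lambda)\subset B_Y(f(x),\rho)\subset f(B_X(x,\lambda' r)).$$
In particular, $\beta_{\lambda'}(X)\le\beta_\lambda(Y)$.
\end{lemma}

\begin{proof}
We have $0<\rho<\infty$, since $f^{-1}$ is continuous and $X$ is unbounded. If $y\in B_X(x,r)$, then $\|f(y)-f(x)\|\le\eta(1/\lambda')\rho<\rho/\lambda$. The last inclusion follows from the definition of $\rho$. Finally, the rank of a composition is at most the rank of each factor.
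\end{proof}

\begin{example}\label{definable}
If $Y$ is definable, the sets $B_Y(y,r)$ form a definable family. By the triangulation and trivialization theorems \cite[Chapters 8 and 9]{vdD}, their Betti numbers are uniformly bounded. Thus $\beta_\lambda(Y)<\infty$ for every $\lambda>1$.
\end{example}

\begin{example}\label{real}
The real curve $y=\sin x$ is linearly locally contractible and is not algebraic. The polygonal approximations of the von Koch arc have uniformly bounded coarse Betti numbers and unbounded length. Thus, for real sets, coarse Betti numbers control neither algebraicity nor volume.
\end{example}

We can now state the two global results. The degree of an algebraic set is the sum of the degrees of its irreducible components.

\begin{theorem}\label{chow}
An analytic subset $X\subset\C^n$ is algebraic if and only if it has bounded coarse Betti numbers. In this case,
$$\deg X\le C(n,\lambda)\,\beta_\lambda(X)\quad\mbox{for every }\lambda>1.$$
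If $X$ is nonempty and has no isolated points, the following are equivalent:
\begin{enumerate}
\item $X$ is algebraic;
\item $X$ is quasisymmetric at infinity to a definable set;
\item $X$ has bounded coarse Betti numbers at infinity.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{rigidity}
Let $X\subset\C^n$ be an analytic subset of pure dimension $d\ge1$. The following are equivalent:
\begin{enumerate}
\item $X$ is an affine linear subspace;
\item $X$ is quasisymmetric at infinity to some $\R^k$;
\item $X$ is a linearly locally contractible topological manifold.
\end{enumerate}
\end{theorem}

They are proved in Sections \ref{proof chow} and \ref{proof rigidity}, respectively.

\section{Characteristic cycle}\label{cycle}

In this section and the next one, $X$ is a nowhere dense analytic subset of an open set $\Omega\subset\C^n$. We fix a locally finite complex analytic Whitney stratification of $X$ with connected strata.

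We identify $\xi\in\C^n$ with the real covector ${\rm Re}\sum\xi_k\,dz_k$, which is the scalar product with $\nu=\bar\xi$. The conormal bundle of a stratum $S$ is then
$$T^*_S=\{(y,\xi)\in S\times\C^n;\ \bar\xi\perp T_yS\}.$$
Its closure $\Lambda_S$ in $\Omega\times\C^n$ is an analytic set of pure dimension $n$, invariant under multiplication of $\xi$ by scalars. The set $\Lambda_S\setminus T_S^*$ is analytic of smaller dimension.

We use the following basic result of stratified Morse theory.

\begin{lemma}[{See \cite[Part II, 6.A]{GM}, \cite[Section 10.3]{KS} and \cite[Chapters 5 and 6]{Schurmann}}]\label{morse}
Let $P$ be a perverse sheaf of $\kk$-vector spaces on $\Omega$, supported on $X$ and constructible for the stratification. There are integers $n_S(P)\ge0$ with the following property. Let $\varphi$ be a real analytic function near $y\in S$. Suppose that $\varphi|_S$ has a nondegenerate critical point of index $j$ at $y$, and that $d\varphi(y)$ is nonzero and lies in no $\Lambda_{S'}$ with $S'\ne S$. Then the cohomology of $(R\Gamma_{\{\varphi\ge\varphi(y)\}}P)_y$ is concentrated in degree $j-\dim_\C S$, where it has dimension $n_S(P)$. The cycle $\sum n_S(P)\Lambda_S$ does not depend on the stratification.
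\end{lemma}

The constant sheaf $\kk_X$ need not be a shift of a perverse sheaf. We therefore work with its perverse cohomology sheaves $P^a={}^pH^a(\kk_X)$. They are constructible for the same stratification, and only finitely many are nonzero.

\begin{definition}
The {\bf total characteristic cycle} of $X$ is $\Lambda(X)=\sum_S n_S\Lambda_S$, where $n_S=\sum_a n_S(P^a)$. Let $\omega_1$ and $\omega_2$ be the Euclidean K\"ahler forms of the two factors of $\Omega\times\C^n$. For $0\le i\le n-1$ and a Borel set $E\subset\Omega$, we put
$$\mu_i(E)=\sum_S n_S\int_{\Lambda_S\cap(E\times B(0,1))}\frac{\omega_1^i\wedge\omega_2^{n-i}}{i!\,(n-i)!},$$
and we define
$$\Theta(X;z,r)=\sum_{i=0}^{n-1}r^{-2i}\mu_i(B(z,r)).$$
\end{definition}

The sum defining $n_S$ has no signs. Since analytic sets have locally finite volume, the $\mu_i$ are positive measures, finite on compact subsets of $\Omega$. Replacing $B(0,1)$ by $B(0,t)$ multiplies $\mu_i(E)$ by $t^{2(n-i)}$, because $\Lambda_S$ is conic. Hence, by Wirtinger's theorem, $r^{2n}\Theta(X;z,r)$ is the volume of $\Lambda(X)$ in $B(z,r)\times B(0,r)$. Dilating $X$ and $E$ by a factor $r$ multiplies $\mu_i(E)$ by $r^{2i}$.

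Let $S$ be a stratum of complex dimension $s$ and let $\nu$ be a normal vector at $y\in S$. The shape operator $A_\nu$ is symmetric and anticommutes with the complex structure. Its eigenvalues are therefore $\pm\kappa_1,\dots,\pm\kappa_s$, with $\kappa_1\ge\dots\ge\kappa_s\ge0$. We denote by $\sigma_j=\sigma_j(y,\nu)$ the $j$-th elementary symmetric function of $\kappa_1^2,\dots,\kappa_s^2$, with $\sigma_0=1$ and $\sigma_j=0$ for $j<0$. We write $dy$ for $\HH^{2s}$ on $S$, and $d\nu$ for the Lebesgue measure on the normal space.

\begin{lemma}\label{density}
For $t>0$ we have
$$t^{2(n-i)}\mu_i(E)=\sum_S n_S\int_{S\cap E}\int_{\|\nu\|<t}\sigma_{\dim S-i}\;d\nu\,dy.$$
\end{lemma}

\begin{proof}
Let $s=\dim S$. The tangent space of the normal bundle of $S$ at $(y,\nu)$ consists of the vectors $(v,-A_\nu v+w)$, with $v$ tangent and $w$ normal to $S$. For $u>0$, the metric $\|dy\|^2+u\|d\nu\|^2$ thus induces the volume element
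$$u^{n-s}\prod_{l=1}^s(1+u\kappa_l^2)\;d\nu\,dy.$$
On the complex manifold $T_S^*$, this volume element equals $(\omega_1+u\omega_2)^n/n!$ by Wirtinger's theorem. It remains to compare the coefficients of $u^{n-i}$.
\end{proof}

\begin{remark}\label{chern}
If $X$ is smooth of dimension $d$, then $\mu_d$ is a constant multiple of the volume of $X$, and $\mu_{d-1}$ is a constant multiple of $\|A\|^2\,d\HH^{2d}$, where $A$ is the second fundamental form. The remaining $\mu_i$ are curvature integrals of higher order (cf.\ \cite{Griffiths}).
\end{remark}

We close the section with the two properties of $\Theta$ that will be needed. Let $X_d$ denote the union of the $d$-dimensional irreducible components of $X$.

\begin{proposition}\label{theta}
For balls $B(z,r)\Subset\Omega$, the following hold.
\begin{enumerate}
\item $\sum_d r^{-2d}\HH^{2d}(X_d\cap B(z,r))\le C(n)\,\Theta(X;z,r)$.
\item $\Theta(X;z,r)$ is nondecreasing in $r$.
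\end{enumerate}
\end{proposition}

\begin{proof}
Near $\HH^{2d}$-almost every point of $X_d$, the set $X$ coincides with a stratum $S$ of dimension $d$. There $\kk_X$ is a shift of the perverse sheaf $\kk_S[d]$, so $n_S=1$. Lemma \ref{density} gives
$$\mu_d(E)\ge\frac{\pi^{n-d}}{(n-d)!}\,\HH^{2d}(X_d\cap E),$$
which proves (1).

For (2), we show that each $r^{-2i}\mu_i(B(z,r))$ is nondecreasing. This is clear for $i=0$. For $i\ge1$, take a smooth nonincreasing function $\chi$ on $[0,\infty)$, with compact support and equal to $1$ near $0$. Let $p(y,\xi)=y$. The formula
$$T(\alpha)=\sum_Sn_S\int_{\Lambda_S}\chi(\|\xi\|^2)\;p^*\alpha\wedge\omega_2^{n-i}$$
defines a positive current of bidimension $(i,i)$ on $\Omega$. By homogeneity, its trace measure is a positive constant multiple of $\mu_i$.

We claim that $T$ is closed. By Stokes' theorem on analytic sets, $T(d\gamma)$ is, up to sign, the integral over $\Lambda(X)$ of
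$$\chi'(\|\xi\|^2)\;p^*\gamma\wedge d\|\xi\|^2\wedge\omega_2^{n-i}.$$
Consider the vector field generating the multiplication of $\xi$ by unit scalars. It is tangent to $T_S^*$ and nonzero almost everywhere. Its contractions with $p^*\gamma$ and with $d\|\xi\|^2$ vanish, and its contraction with $\omega_2$ is a multiple of $d\|\xi\|^2$. Hence its contraction with the form above is zero. That form has top degree on $T_S^*$, so it vanishes there. This proves the claim, and (2) follows from Lelong's monotonicity theorem for closed positive currents \cite[Chapter III, Section 5]{Demailly}.
\end{proof}

\section{Distance functions}\label{distance}

For $x\in\C^n$, let $\varphi_x(z)=\frac12\|z-x\|^2$. A point $y\in S$ is a critical point of $\varphi_x|_S$ exactly when $\nu=x-y$ is normal to $S$. The Hessian is then $I-A_\nu$, so the index is the number of $l$ with $\kappa_l>1$. Let
$$e\colon\Omega\times\C^n\to\C^n,\qquad e(y,\xi)=y+\bar\xi.$$
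The description of the tangent space in the proof of Lemma \ref{density} shows that the Jacobian of $e|_{T_S^*}$, with respect to $d\nu\,dy$, is
\begin{equation}\label{jacobian}
|\det(I-A_\nu)|=\prod_{l}|1-\kappa_l^2|.
\end{equation}

We call $x$ {\bf generic} if $x\notin X$ and, for every stratum $S$, the point $x$ is a regular value of $e|_{T_S^*}$ and does not belong to $e(\Lambda_S\setminus T_S^*)$. Almost every $x$ is generic, by Sard's theorem and because $\dim_\C(\Lambda_S\setminus T_S^*)<n$.

For generic $x$, Lemma \ref{morse} applies at every critical point of $\varphi_x$ on every stratum. These points do not accumulate in $\Omega$. Indeed, if critical points on $S$ converge to $y\in\Omega$, then $(y,\overline{x-y})\in\Lambda_S$. By genericity, $y$ is a nondegenerate critical point on $S$, and so it is isolated.

\begin{definition}
The {\bf type} of a critical point of index $j$ on $S$ is $\dim_\C S-j\in\{0,\dots,n-1\}$. For generic $x$, we put
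$$c_i(x,t;E)=\sum_Sn_S\,\#\{\mbox{critical points of $\varphi_x|_S$ of type $i$ in } E\cap B(x,t)\}$$
and $c_i(x,t)=c_i(x,t;\Omega)$. A radius $t$ is {\bf regular} for $x$ if no critical point is at distance $t$ from $x$.
\end{definition}

A fixed $t>0$ is regular for almost every $x$, since $T_S^*\cap\{\|\xi\|=t\}$ has real dimension $2n-1$.

\begin{proposition}\label{average}
For every Borel set $E\Subset\Omega$ and every $t>0$,
$$t^{2(n-i)}\mu_i(E)-\sum_{l\ne i}t^{2(n-l)}\mu_l(E)\le\int_{\C^n}c_i(x,t;E)\,dx\le t^{2(n-i)}\mu_i(E).$$
\end{proposition}

\begin{proof}
On the normal bundle of a stratum, let $J_j(y,\nu)$ be equal to \eqref{jacobian} if exactly $j$ of the $\kappa_l$ exceed $1$, and to $0$ otherwise. By the area formula,
$$\int_{\C^n}c_i(x,t;E)\,dx=\sum_Sn_S\int_{S\cap E}\int_{\|\nu\|<t}J_{\dim S-i}\;d\nu\,dy.$$
By Lemma \ref{density}, it is enough to prove the pointwise inequalities
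$$\sigma_j-\sum_{m\ne j}\sigma_m\le J_j\le\sigma_j.$$
They are trivial for $j<0$. For $0\le j\le\dim S$ we have $J_j\le\kappa_1^2\cdots\kappa_j^2\le\sigma_j$. Moreover,
$$\sum_m(-1)^mJ_m=\prod_l(1-\kappa_l^2)=\sum_m(-1)^m\sigma_m.$$
The nonnegative numbers $\sigma_m-J_m$ thus have alternating sum zero. Hence
$\sigma_j-J_j\le\sum_{m\ne j}(\sigma_m-J_m)\le\sum_{m\ne j}\sigma_m$.
\end{proof}

The last result of this section says that critical points of one type cannot cancel each other, whatever the singularities of $X$ are.

\begin{proposition}\label{survive}
Let $x$ be generic, and let $t<T$ be regular radii for $x$ with $B(x,T)\Subset\Omega$. Then
$$\dim H^*(X\cap B(x,t))\le\sum_lc_l(x,t)$$
and, for every $i$,
$$\rank\big(H^*(X\cap B(x,T))\to H^*(X\cap B(x,t))\big)\ge c_i(x,t)-4\sum_{l\ne i}c_l(x,T).$$
\end{proposition}

\begin{proof}
Write $B_r=B(x,r)$. Define $c_l^a(r)$ in the same way as $c_l(x,r)$, with $n_S(P^a)$ in place of $n_S$, and put $c_l^a=0$ for $l\notin\{0,\dots,n-1\}$. Let
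$$D^a=\sum_{l\ne i}c_l^a(T),\qquad D=\sum_aD^a=\sum_{l\ne i}c_l(x,T).$$

By Lemma \ref{morse}, a critical point of type $l$ contributes to the cohomology of $P^a$ only in degree $-l$. The Morse inequalities for sheaves \cite[Section 5.4]{KS} therefore give
\begin{align}
\dim H^{-l}(B_r;P^a)&\le c_l^a(r)\qquad(r=t,T),\label{m1}\\
\dim H^{-l}(B_T,B_t;P^a)&\le c_l^a(T),\label{m2}\\
\dim H^{-i}(B_t;P^a)&\ge c_i^a(t)-c_{i-1}^a(t)-c_{i+1}^a(t).\label{m3}
\end{align}
The cokernel of $H^{-i}(B_T;P^a)\to H^{-i}(B_t;P^a)$ embeds in $H^{-i+1}(B_T,B_t;P^a)$. By \eqref{m2} and \eqref{m3},
\begin{equation}\label{column}
\rank\big(H^{-i}(B_T;P^a)\to H^{-i}(B_t;P^a)\big)\ge c_i^a(t)-2D^a.
\end{equation}

For $r=t,T$, the perverse truncations of $\kk_X$ give a spectral sequence
$$E_2^{p,a}(r)=H^p(B_r;P^a)\ \Longrightarrow\ H^{p+a}(X\cap B_r),$$
and restriction from $B_T$ to $B_t$ is a morphism of spectral sequences. Together with \eqref{m1}, this proves the first assertion.

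Consider the column $V(r)=\bigoplus_aE_2^{-i,a}(r)$. By \eqref{column}, the map $V(T)\to V(t)$ has rank at least $c_i(x,t)-2D$. By \eqref{m1}, all the other columns together have dimension at most $D$. The differential $d_m$, $m\ge2$, increases $p$ by $m$, so no differential has both its source and its target in the column $p=-i$. It follows that
$$\bigoplus_aE_\infty^{-i,a}(r)=Z(r)/N(r),\qquad N(r)\subset Z(r)\subset V(r),$$
where $Z(r)$ has codimension at most $D$ in $V(r)$, and $\dim N(r)\le D$. The induced map $Z(T)/N(T)\to Z(t)/N(t)$ thus has rank at least $c_i(x,t)-4D$. The rank of a map of finite dimensional filtered spaces is at least the rank of the associated graded map, which finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{chow}}\label{proof chow}

We first prove the local comparison announced in the Introduction.

\begin{theorem}\label{local}
For $n\ge1$ and $\lambda>1$ there is $C=C(n,\lambda)$ such that every nowhere dense analytic subset $X$ of a ball $B(a,2R)\subset\C^n$ satisfies
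$$C^{-1}\beta_\lambda(X;B(a,R/2))\le\Theta(X;a,R)\le C\,\beta_\lambda(X;B(a,2R))$$
and
\begin{equation}\label{volume}
\sum_dR^{-2d}\,\HH^{2d}(X_d\cap B(a,R))\le C\,\beta_\lambda(X;B(a,2R)).
\end{equation}
\end{theorem}

\begin{proof}
Analytic sets are locally contractible and $\kk$ is a field, so ranks may be computed in singular homology or in sheaf cohomology. We begin with the upper bound for $\Theta$, which implies \eqref{volume} by Proposition \ref{theta}.

Let $\beta=\beta_\lambda(X;B(a,2R))$, which we may suppose finite. Put $U=B(a,3R/2)$ and $L=2\lambda+1$. For every ball $B(x,Lt)\subset U$, centred on $X$ or not,
\begin{equation}\label{ambient}
\rank\big(H^*(X\cap B(x,Lt))\to H^*(X\cap B(x,t))\big)\le\beta.
\end{equation}
Indeed, either $X\cap B(x,t)$ is empty, or it contains a point $y$, and then
$$B(x,t)\subset B(y,2t)\subset B(y,2\lambda t)\subset B(x,Lt).$$

Let $0<\varepsilon\le1/(1+L)$, to be chosen later. Define
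$$w_i=\varepsilon^{-(i+1)^2},\qquad G(z,r)=\sum_{i=0}^{n-1}w_i\,r^{2(n-i)}\mu_i(B(z,r)).$$

\medskip
\noindent{\it Claim 1.} There is $C_1=C_1(n)$ such that, whenever $B(z,2r)\subset U$,
$$G(z,r)\le C_1\varepsilon^{-3n^2}\beta\,r^{2n}+5nL^{2n}\varepsilon\,G(z,2r).$$

After a dilation, we may suppose that $r=1$. Write $B=B(z,1)$ and $2B=B(z,2)$. Fix $i$ and $0<t\le1/(1+L)$. If $x\in B(z,1+t)$, then $B(x,Lt)\subset2B$. For almost every such $x$, Proposition \ref{survive} and \eqref{ambient} give
$$c_i(x,t;B)\le\beta+4\sum_{l\ne i}c_l(x,Lt;2B).$$
The left side vanishes if $x\notin B(z,1+t)$. We integrate in $x$, applying the lower bound of Proposition \ref{average} on the left and its upper bound on the right:
$$t^{2(n-i)}\mu_i(B)-\sum_{l\ne i}t^{2(n-l)}\mu_l(B)\le\beta\vol(2B)+4\sum_{l\ne i}(Lt)^{2(n-l)}\mu_l(2B).$$
Therefore
\begin{equation}\label{key}
\mu_i(B)\le t^{-2n}\beta\vol(2B)+5L^{2n}\sum_{l\ne i}t^{2(i-l)}\mu_l(2B).
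\end{equation}
We use \eqref{key} at the scale $t=\varepsilon^{i+1}$, which depends on $i$. For this choice,
$$w_i\,t^{2(i-l)}=\varepsilon^{(i-l)^2}w_l\le\varepsilon w_l\quad(l\ne i),\qquad w_i\,t^{-2n}\le\varepsilon^{-3n^2}.$$
Multiplying \eqref{key} by $w_i$ and summing over $i$, we obtain the claim, because $\sum_lw_l\mu_l(2B)\le G(z,2)$.

\medskip
\noindent{\it Claim 2.} For a suitable $\varepsilon=\varepsilon(n,\lambda)$, the number
$$Q=\sup\{G(z,r);\ B(z,4r)\subset U\}$$
is at most $2C_1\varepsilon^{-3n^2}\beta R^{2n}$.

\medskip
We use a standard absorption argument (cf.\ \cite[Section 2.8]{Simon}). Since $U\Subset B(a,2R)$, each $\mu_i(U)$ is finite, and so is $Q$. Suppose that $B(z,4r)\subset U$. The ball $B(z,2r)$ is covered by $K=K(n)$ balls $B(z_j,r/2)$ with $z_j\in B(z,2r)$. As $B(z_j,2r)\subset U$, we have
$$G(z,2r)\le4^{2n}\sum_jG(z_j,r/2)\le4^{2n}KQ.$$
By Claim 1,
$$Q\le C_1\varepsilon^{-3n^2}\beta R^{2n}+5n(4L)^{2n}K\varepsilon\,Q.$$
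The claim follows on taking $\varepsilon=(10n(4L)^{2n}K)^{-1}$.

\medskip
Now cover $B(a,R)$ by $K'=K'(n)$ balls $B(z_j,R/8)$ with $z_j\in B(a,R)$. Since $w_i\ge1$ and $B(z_j,R/2)\subset U$,
$$R^{2n}\Theta(X;a,R)\le8^{2n}\sum_jG(z_j,R/8)\le8^{2n}K'Q.$$
By Claim 2, this proves the upper bound.

For the lower bound, let $B(x,\lambda r)\subset B(a,R/2)$, and put $\rho=(\lambda-1)r/2$ and $t=(\lambda+1)r/2$. If $x'\in B(x,\rho)$, then $B(x,r)\subset B(x',t)\subset B(x,\lambda r)$. For almost every such $x'$, Proposition \ref{survive} gives
$$b_\lambda(X;x,r)\le\dim H^*(X\cap B(x',t))\le\sum_lc_l(x',t;B(x,\lambda r)).$$
Integrating in $x'$ and using Proposition \ref{average}, we get
$$b_\lambda(X;x,r)\vol B(x,\rho)\le(\lambda r)^{2n}\,\Theta(X;x,\lambda r).$$
Finally, $\Theta(X;x,\lambda r)\le\Theta(X;x,R/2)\le4^n\Theta(X;a,R)$ by Proposition \ref{theta}.
\end{proof}

We recall the classical criterion for algebraicity.

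\begin{lemma}[{Stoll \cite{Stoll}, Bishop \cite{Bishop}; see \cite[Section 17]{Chirka}}]\label{stoll}
An analytic subset $Z\subset\C^n$ of pure dimension $d$ is algebraic if and only if $R^{-2d}\HH^{2d}(Z\cap B(0,R))$ remains bounded as $R\to\infty$. In this case, the limit is $\frac{\pi^d}{d!}\deg Z$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{chow}]
We may suppose that $X\ne\C^n$, so that $X$ is nowhere dense. If $X$ is algebraic, Example \ref{definable} shows that $\beta_\lambda(X)<\infty$. Conversely, suppose that $\beta_\lambda(X)<\infty$. Then \eqref{volume} and Lemma \ref{stoll} show that each $X_d$ is algebraic and that $\deg X\le C(n,\lambda)\beta_\lambda(X)$.

Now let $X$ be nonempty and without isolated points. In particular, $X$ is unbounded. The implication $(1)\Rightarrow(2)$ is trivial.

Suppose (2), and let $f\colon X\setminus K\to Y\setminus K'$ be quasisymmetric, with $Y$ definable. Choose a closed ball containing $K'$, let $Y'$ be its complement in $Y$, and put $X'=f^{-1}(Y')$. Then $Y'$ is definable and $X\setminus X'$ is bounded. By Lemma \ref{qs} and Example \ref{definable}, $\beta_{\lambda'}(X')<\infty$ for some $\lambda'$. The balls of $X$ and $X'$ with centre $x$ and radius at most $\|x\|/2$ coincide when $\|x\|$ is large. This gives (3).

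Suppose (3), with constants $\lambda,\varepsilon_0,R_0$, and put $\delta=\min\{\varepsilon_0,1\}/4$. If $\|a\|\ge2R_0$ and $B(x,\lambda r)\subset B(a,2\delta\|a\|)$, then $\|x\|\ge\|a\|/2\ge R_0$ and $r\le\varepsilon_0\|x\|$. By \eqref{volume}, there is $M$ such that
$$\HH^{2d}(X_d\cap B(a,\delta\|a\|))\le M\|a\|^{2d}\quad\mbox{whenever }\|a\|\ge2R_0.$$
For large $j$, the shell $\{2^j\le\|z\|\le2^{j+1}\}$ is covered by a number of these balls which depends only on $n$ and $\delta$. Since $X_0=\emptyset$, only $d\ge1$ occurs, and summing over the shells gives $\HH^{2d}(X_d\cap B(0,R))=O(R^{2d})$. By Lemma \ref{stoll}, $X$ is algebraic.
\end{proof}

The following examples show that one can neither fix the centre of the balls nor omit a homological degree.

\begin{example}
Let $X\subset\C^2$ be the graph of $e^z$. The set $X\cap B(0,r)$ is homeomorphic to $\{z;\ |z|^2+e^{2{\rm Re}\,z}<r^2\}$, which is convex. Thus the balls centred at the origin do not detect that $X$ is transcendental.
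\end{example}

\begin{example}
For $n\ge2$ and $0\le j\le n-1$, consider the transcendental hypersurface
$$Y_j=\{z\in\C^n;\ z_l\in\Z[\sqrt{-1}]\mbox{ for some }l\le j+1\}.$$
By the nerve theorem, its intersection with a polydisc $D_1\times\dots\times D_n$ of radius $r$ is homotopy equivalent to the join of the finite sets $D_l\cap\Z[\sqrt{-1}]$, $l\le j+1$. For $r\ge1$ this join is a wedge of $j$-spheres, and for $r\le1$ it has boundedly many vertices. Hence, for $\lambda\ge\sqrt n$, the coarse Betti numbers of $Y_j$ are bounded in every degree other than $j$.
\end{example}

The degree itself is not a bi-Lipschitz invariant \cite{BFSV}. Nevertheless, the size of the whole characteristic cycle is preserved up to a bounded factor, even by quasisymmetric mappings. For an analytic subset $X\subsetneq\C^n$, put $\Theta(X)=\lim_{R\to\infty}\Theta(X;0,R)\in[0,\infty]$. By Remark \ref{chern}, this quantity involves curvature as well as volume.

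\begin{corollary}
If $X\subsetneq\C^n$ and $Y\subsetneq\C^m$ are analytic subsets of positive dimension and $f\colon X\to Y$ is an $\eta$-quasisymmetric homeomorphism, then
$$C^{-1}\Theta(Y)\le\Theta(X)\le C\,\Theta(Y),\qquad C=C(n,m,\eta).$$
\end{corollary}

\begin{proof}
By Theorem \ref{local}, $\Theta(X)$ is comparable to $\beta_\lambda(X)$ for each $\lambda>1$, and likewise for $Y$. Apply Lemma \ref{qs} to $f$ and to $f^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{rigidity}}\label{proof rigidity}

Let $X\subset\C^n$ be an algebraic set of pure dimension $d\ge1$. Its tangent cone at infinity $C_\infty(X)$ is the set of limits of sequences $z_j\in s_jX$ with $s_j\to0^+$. We recall that $C_\infty(X)$ is a complex algebraic cone of pure dimension $d$, and that $\dist(p,sX)\to0$ as $s\to0^+$ for each $p\in C_\infty(X)$ (see \cite{FS20} and \cite{LP}). We write
$$H^*_\infty(X)=\varinjlim_RH^*(X\setminus\overline{B(0,R)}).$$

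Theorem \ref{rigidity} will follow from the next proposition. In its proof, Claim 2 is a cohomological form of Prill's theorem \cite{Prill}, and Claim 3 adapts the covering argument of \cite{FS20}.

\begin{proposition}\label{sphere}
Let $X\subset\C^n$ be an analytic subset of pure dimension $d\ge1$ which is linearly locally contractible at infinity. If $H^*_\infty(X)\cong H^*(\mathbb S^{2d-1})$ for every finite prime field $\kk$, then $X$ is an affine linear subspace.
\end{proposition}

\begin{proof}
A null-homotopic inclusion has rank one in homology. By Theorem \ref{chow}, $X$ is algebraic. Let $V=C_\infty(X)$ and $\Gamma=V\cap\mathbb S^{2n-1}$, and let $\lambda$ be the constant of contractibility.

Let $p\in\Gamma$, let $\varepsilon>0$ be sufficiently small, and then let $s>0$ be sufficiently small. There is a point $p_s\in sX\cap B(p,\varepsilon)$. The hypothesis applies to the ball of $X$ with centre $p_s/s$ and radius $2\varepsilon/s$. It shows that
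\begin{equation}\label{null}
sX\cap B(p,\varepsilon)\subset sX\cap B(p,(2\lambda+1)\varepsilon)\quad\mbox{is null-homotopic.}
\end{equation}

\medskip
\noindent{\it Claim 1.} $H^*(\Gamma)\cong H^*_\infty(X)$.

\medskip
Let $W=\{(z,s)\in\C^n\times\R;\ s>0,\ z\in sX\}$, let $\iota\colon W\to\C^n\times\R$ be the inclusion, and put $\Psi=R\iota_*\kk_W$. For $p\in\mathbb S^{2n-1}$, the cohomology of the stalk of $\Psi$ at $(p,0)$ is
$$\varinjlim_{\varepsilon,\delta\to0}H^*\big(W\cap(B(p,\varepsilon)\times(0,\delta))\big).$$
It vanishes if $p\notin\Gamma$. If $p\in\Gamma$, these sets are nonempty. By Hardt's semialgebraic triviality theorem, the pairs in \eqref{null} form a trivial family over $s\in(0,\delta)$ for small $\delta$. Hence the transition map from radius $(2\lambda+1)\varepsilon$ to radius $\varepsilon$ vanishes in reduced cohomology, and the stalk is $\kk$ in degree $0$. The natural morphism $\kk\to\Psi$ therefore identifies the restriction of $\Psi$ to $\mathbb S^{2n-1}\times\{0\}$ with $\kk_\Gamma$.

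Since the sphere is compact, we obtain
$$H^*(\Gamma)=\varinjlim_{\delta\to0}H^*(W_\delta),\qquad W_\delta=W\cap\{1-\delta<\|z\|<1+\delta,\ s<\delta\}.$$
The mapping $(z,s)\mapsto z/s$ sends $W_\delta$ onto $X\cap\{\|x\|>(1-\delta)/\delta\}$. Its fibre over $x$ is the nonempty interval
$$\frac{1-\delta}{\|x\|}<s<\min\Big\{\delta,\frac{1+\delta}{\|x\|}\Big\},$$
whose endpoints are continuous in $x$. These mappings are thus homotopy equivalences, and they commute with the inclusions as $\delta\to0$. This proves the claim.

\medskip
\noindent{\it Claim 2.} $V$ is a linear subspace.

\medskip
The link $\Gamma$ is a circle bundle over the projective variety $\mathbb P(V)$. Up to sign, its Euler class is the hyperplane class $h$. Let $\kk=\mathbb F_q$, with $q$ prime. By Claim 1, $\Gamma$ has the cohomology of $\mathbb S^{2d-1}$. Hence $\mathbb P(V)$ is connected, and the Gysin sequence shows that $H^{2d-2}(\mathbb P(V))$ is spanned by $h^{d-1}$.

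This group is a direct sum of copies of $\kk$, one for each irreducible component of $\mathbb P(V)$, and the coordinates of $h^{d-1}$ are the degrees of the components. So $V$ is irreducible and its degree is not divisible by $q$. As $q$ is arbitrary, $\deg V=1$.

\medskip
\noindent{\it Claim 3.} $X$ is the graph of an affine mapping $V\to V^\perp$.

\medskip
Let $\pi\colon\C^n\to V$ be the orthogonal projection. Since $\ker\pi\cap C_\infty(X)=\{0\}$, there is $M$ such that
\begin{equation}\label{proper}
\|z\|\le M(1+\|\pi(z)\|)\quad\mbox{for all }z\in X.
\end{equation}
Thus $\pi|_X$ is a finite branched covering, with $m\ge1$ sheets, unbranched outside a proper algebraic subset $\Sigma\subset V$. Choose a unit vector $p\in V$ which is not tangent to $\Sigma$ at infinity. For small $\varepsilon$ and then small $s$, the ball $D=V\cap B(p,(2\lambda+1)\varepsilon)$ does not meet $s\Sigma$. Hence $sX\cap\pi^{-1}(D)$ has $m$ connected components, each containing one point over $p$.

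These $m$ points are bounded by \eqref{proper}, and their limits as $s\to0$ lie in $V\cap\pi^{-1}(p)=\{p\}$. For small $s$ they all belong to $B(p,\varepsilon)$. By \eqref{null}, they lie in a single component of $sX\cap\pi^{-1}(D)$, so $m=1$.

Over $V\setminus\Sigma$, the set $X$ is therefore the graph of a holomorphic mapping. By \eqref{proper} and the theorems of Riemann and Liouville, this mapping is the restriction of an affine one. Since $X$ has pure dimension $d$, it is the closure of that graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Clearly (1) implies (2) and (3). We check that each of (2) and (3) implies the hypotheses of Proposition \ref{sphere}.

Suppose (2). After restriction, we have an $\eta$-quasisymmetric homeomorphism $f\colon X'\to\R^k\setminus\overline{B(0,R)}$, where $X\setminus X'$ is bounded. By invariance of domain, $k=2d$. Both $f$ and $f^{-1}$ preserve bounded sets, so $H_\infty^*(X)\cong H^*(\mathbb S^{2d-1})$.

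Fix $x_0\in X'$ and apply Lemma \ref{qs} with $\lambda=2$. Let $\|x\|$ be large and $\lambda'r\le\|x\|/2$. Then $\|x-x_0\|\ge\lambda'r$, so $\rho\le\|f(x)-f(x_0)\|$. Since $\|f(x)\|$ is also large, the Euclidean ball $B(f(x),\rho/2)$ does not meet $\overline{B(0,R)}$. Its preimage is contractible and lies between $B_X(x,r)$ and $B_X(x,\lambda'r)$. Thus $X$ is linearly locally contractible at infinity.

Suppose (3). Every compact subset of $X$ lies in a ball, so it is null-homotopic in $X$. Hence $X$ is a simply connected acyclic manifold of dimension $2d$. By Poincar\'e duality, $H_c^*(X)$ is $\kk$ in degree $2d$ and zero otherwise. The exact sequence
$$\cdots\to H_c^j(X)\to H^j(X)\to H_\infty^j(X)\to H_c^{j+1}(X)\to\cdots$$
gives $H^*_\infty(X)\cong H^*(\mathbb S^{2d-1})$.
\end{proof}

We end with two applications. The first is a curvature estimate in which no volume bound is assumed.

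\begin{corollary}\label{curvature}
Let $X$ be a closed complex submanifold of $B(0,2)\subset\C^n$, of pure dimension $d\ge1$. Suppose that $B_X(x,r)\subset B_X(x,\lambda r)$ is null-homotopic whenever $x\in X$ and $B(x,\lambda r)\subset B(0,2)$. Then the second fundamental form of $X$ satisfies $\|A\|\le C(n,\lambda)$ on $X\cap B(0,1)$.
\end{corollary}

\begin{proof}
Otherwise there are such manifolds $X_j$, of a fixed dimension, for which the supremum of $\|A\|$ on $X_j\cap B(0,1)$ tends to infinity. Let $x_j$ maximize $(3/2-\|x\|)\|A(x)\|$ on $X_j\cap\overline{B(0,3/2)}$, and put $Y_j=\|A(x_j)\|\,(X_j-x_j)$. Then $Y_j$ has $\|A(0)\|=1$ and $\|A\|\le2$ in $B(0,R_j)$, where $R_j\to\infty$.

By the curvature bound, there is $\rho\in(0,1)$ with the following property. For $y\in Y_j\cap B(0,R_j-1)$, the component of $B_{Y_j}(y,\rho)$ through $y$ is a holomorphic graph of slope at most $1$, over a domain of $T_yY_j$ containing the ball of radius $\rho/2$. By the contractibility hypothesis, this component contains all of $B_{Y_j}(y,\rho/\lambda)$. Hence a subsequence converges smoothly on compact sets, with a single sheet, to a closed complex submanifold $Y\subset\C^n$ with $\|A(0)\|=1$.

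Near any compact part of $Y$, the manifold $Y_j$ is, for large $j$, the graph of a normal section which tends to zero. We may therefore lift $B_Y(y,r)$ into $B_{Y_j}(y_j,2r)$, where $y_j$ is the lift of $y$, contract it in $B_{Y_j}(y_j,2\lambda r)$, and project the contraction into $B_Y(y,3\lambda r)$. Thus $Y$ is linearly locally contractible. By Theorem \ref{rigidity} it is affine, a contradiction.
\end{proof}

The second application concerns the inner distance $d_X$, that is, the infimum of the lengths of paths in $X$. Fernandes and Sampaio \cite{FS26} proved that for all $n$ and $m$ there is $c(n,m)>1$ with the following property: a connected pure dimensional algebraic set $X\subset\C^n$ with $\deg X\le m$ and $\sup_{x\ne y}d_X(x,y)/\|x-y\|<c(n,m)$ is affine. The next corollary removes the assumptions on algebraicity and degree. The link between small distortion and contractibility goes back to Gromov \cite{Gromov}.

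\begin{corollary}\label{gap}
There is $c=c(n)>1$ such that every nonempty pure dimensional analytic subset $X\subset\C^n$ satisfying $d_X(x,y)\le c\|x-y\|$ for all $x,y\in X$ is an affine linear subspace.
\end{corollary}

\begin{proof}
Write $\delta(z)=\dist(z,X)$ and $\tau=\frac12\sqrt{c^2-1}$. A shortest path in $X$ from $x$ to $y$ lies in the ellipsoid with foci $x,y$ and minor semi-axis $\tau\|x-y\|$. It meets every real hyperplane orthogonal to $[x,y]$ at a point of this segment. Hence $\delta\le\tau\|x-y\|$ on $[x,y]$. By induction on $k$, it follows that $\delta\le((1+\tau)^k-1)\,{\rm diam}\,F$ on the convex hull of any set $F\subset X$ with $k+1$ points. Choose $c$ so that $(1+\tau)^{2n}-1\le1/12$. By Carath\'eodory's theorem, $\delta\le\frac1{12}\,{\rm diam}\,F$ on the convex hull of every finite set $F\subset X$.

Take a locally finite partition of unity $\{\psi_j\}$ on $\C^n\setminus X$, with $\psi_j$ supported in a ball $B(u_j,\delta(u_j)/2)$. Let $x_j\in X$ be a point nearest to $u_j$. If $\psi_j(z)\ne0$, then $\|x_j-z\|\le3\delta(z)$. Define $T(z)=\sum_j\psi_j(z)x_j$ for $z\notin X$, and $T(z)=z$ for $z\in X$. This mapping is continuous and satisfies
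$$\|T(z)-z\|\le3\delta(z),\qquad\delta(T(z))\le\tfrac12\delta(z).$$
Its iterates converge locally uniformly to a retraction $T_\infty\colon\C^n\to X$ with $\|T_\infty(z)-z\|\le6\delta(z)$.

Composing the radial contraction of $B(x,r)$ with $T_\infty$, we see that $B_X(x,r)$ contracts in $B_X(x,7r)$ for every $x\in X$. Thus $\beta_7(X)=1$. By Theorem \ref{chow}, $X$ is algebraic, of degree at most some $m=m(n)$. It remains to require $c<c(n,m)$ and to apply the result of \cite{FS26}.
\end{proof}

\end{document}
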